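\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,esint}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Steklov spectrum of a planar domain determines the smoothness of its boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the Sobolev regularity $H^s$, $s\ge 3/2$, of the boundary of a simply connected planar chord-arc domain in terms of its Steklov eigenvalues. We do the same for $C^\infty$ and for real analytic boundaries. In particular, a simply connected Lipschitz domain that is Steklov isospectral to a smooth simply connected domain is itself smooth, so it cannot be a polygon. The case $s=3/2$ gives a spectral description of Weil--Petersson curves.
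\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous caract\'erisons la r\'egularit\'e de Sobolev $H^s$, $s\ge 3/2$, du bord d'un domaine plan corde-arc simplement connexe au moyen de ses valeurs propres de Steklov. Nous traitons aussi les bords $C^\infty$ et analytiques. En particulier, aucun polygone simple n'a le m\^eme spectre de Steklov qu'un domaine lisse simplement connexe.
\end{abstract}

\section{Introduction}

The Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\dots$ of a bounded Lipschitz domain $\Omega\subset\C$ are the numbers $\sigma$ for which the problem
\begin{equation*}
\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega
\end{equation*}
has a nontrivial solution. We take $\Omega$ simply connected and scale it to have perimeter $2\pi$. For the unit disc the eigenvalues are $\sigma_j^\circ=\lceil j/2\rceil$. A regular boundary forces $\sigma_j$ to be close to $\sigma_j^\circ$. The difference decays faster than any power of $j$ if $\partial\Omega$ is smooth, by a theorem of Rozenblum \cite{Ro} and Guillemin--Melrose, and it decays exponentially if $\partial\Omega$ is analytic \cite{PST}.

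The inverse question is whether one can \emph{hear} the regularity of the boundary. Its most basic instance asks whether a domain with corners can have the same Steklov spectrum as a smooth one. As far as we know, this has been open even for convex polygons. We refer to \cite{GP,CGGS} for background and discuss the known cases below.

In this paper we answer the question for simply connected domains, in the whole Sobolev scale from the Weil--Petersson class upwards. Two sequences are involved:
\begin{equation}\label{eqSequences}
\eps_j:=\sigma_j-\lceil j/2\rceil,\qquad\qquad
\delta_n:=\log\frac{(n!)^2}{\sigma_1\sigma_2\cdots\sigma_{2n}} .
\end{equation}
We work with chord-arc domains, a class which contains all bounded simply connected Lipschitz domains. Such a domain is an \emph{$H^s$-domain} if the arc-length parametrization of its boundary belongs to the Sobolev space $H^s$.

\begin{theorem}\label{theoMain}
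Let $\Omega$ be a chord-arc domain of perimeter $2\pi$, and let $s\ge 3/2$. Then $\delta_n\ge0$ for all $n$, and $\Omega$ is an $H^s$-domain if and only if
\begin{equation}\label{eqCriterion}
\sum_{j\ge1} j^{2s-5}\,\eps_j^2+\sum_{n\ge1} n^{2s-4}\,\delta_n<\infty .
\end{equation}
\end{theorem}

The $H^{3/2}$-domains are those bounded by Weil--Petersson curves \cite{Bi}. The second sum cannot be omitted. Indeed, $\eps_j$ is bounded for a square (see \cite{GP}), so the first sum alone converges for all $s<2$.

At the other end of the scale, a single scalar condition turns the known asymptotic formulas into characterizations.

\begin{theorem}\label{theoSmooth}
Let $\Omega$ be a chord-arc domain of perimeter $2\pi$.

\noindent (i) $\partial\Omega$ is $C^\infty$ if and only if $\eps_j=O(j^{-a})$ for every $a>0$ and $\delta_n\to0$.

\noindent (ii) $\partial\Omega$ is real analytic if and only if $\eps_j=O(e^{-cj})$ for some $c>0$ and $\delta_n\to0$.
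\end{theorem}

The necessity of these conditions was known, by \cite{Ro,PST} and the determinant formula of Edward and Wu \cite{EW}. The new assertion is their sufficiency. Together the two theorems answer the inverse question.

\begin{corollary}\label{coroIso}
Let $\Omega_1$ and $\Omega_2$ be bounded simply connected Lipschitz domains with the same Steklov spectrum. If $\partial\Omega_1$ is of class $H^s$ for some $s\ge3/2$, or $C^\infty$, or real analytic, then so is $\partial\Omega_2$.

In particular, a simply connected Lipschitz domain with a corner is never Steklov isospectral to a simply connected $C^{1,\alpha}$-domain with $\alpha>1/2$.
\end{corollary}

Let us outline the proof. One step uses the work of Astala, Prats and Saksman \cite{APS} on the global regularity of quasiconformal maps. They compare the conformal parametrization of a boundary with a geometric one, within a scale of spaces preserved by composition, inversion and harmonic conjugation, so that no smoothness is lost in passing between the two. They also isolate the effect of the boundary in an operator, the Beurling reflection, which vanishes for the flat model and is controlled by the Besov norm of the boundary.

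We work with the homeomorphism $h$ that takes arc-length to the conformal parameter. An analogue of the reflection is the operator $K=G-I$, where $G$ represents the Dirichlet energy of $\Omega$ relative to that of the disc. The matrix of $K$ is given by the Fourier coefficients of
\begin{equation}\label{eqKernel}
\kappa(x,y):=\log\frac{|e^{ih(x)}-e^{ih(y)}|}{|e^{ix}-e^{iy}|}.
\end{equation}
We first show, using the sharp Kellogg theorem of \cite{APS}, that the decay of this matrix is equivalent to the regularity of $\partial\Omega$. We then show that the spectrum measures the decay. The relevant spectral quantity is
\begin{equation}\label{eqTheta}
\Theta(\lambda):=\sum_{j\ge1}\log^+\frac{\lambda}{\sigma_j}-\sum_{j\ge1}\log^+\frac{\lambda}{\sigma_j^\circ},\qquad \lambda>0.
\end{equation}
This function is nonnegative. Its logarithmic average over $\lambda\approx N$ is bounded above and below by squared Hilbert--Schmidt norms of pieces of $K$ at frequency $N$. The lower bound comes from convexity along the path $t\mapsto G^t$, and it needs neither smallness nor smoothness of $K$.

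\medskip

Earlier results on hearing Steklov corners rely on eigenvalue asymptotics. Levitin, Parnovski, Polterovich and Sher \cite{LPPS} found these asymptotics for curvilinear polygons. They were used in \cite{KLPPS} to recover side lengths and information on the angles under genericity assumptions. Dryden, Gordon, Moreno, Rowlett and Villegas-Blas \cite{DGMRV} distinguished triangles and convex quadrilaterals from smooth simply connected domains, and obtained restrictions on the sides of any other convex polygon isospectral to such a domain. That approach has a real obstruction: by \cite{LPPS}, corners of certain angles, such as $\pi/5$, leave no trace in the leading asymptotics. Corollary \ref{coroIso} covers every corner, and requires no piecewise smoothness.

The work closest in spirit to ours concerns domains already known to be smooth. Edward \cite{Ed} expressed the value at $-2$ of the Steklov zeta function as a Sobolev seminorm of the conformal factor. Jollivet and Sharafutdinov \cite{JS1} estimated the values at the other negative even integers and deduced the compactness of smooth isospectral families. In \cite{JS2} they compared the zeta function with that of the disc. For a smooth domain these invariants are, up to constants, moments of $\Theta$. Their derivation presupposes smoothness, which is what we have to prove.

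We claim no novelty for the inequality $\delta_n\ge0$. It belongs to the circle of ideas of Hersch, Payne and Schiffer \cite{HPS}, and for matrices it is a known inequality between symplectic and ordinary eigenvalues \cite{BJ}. Theorems \ref{theoMain} and \ref{theoSmooth} may be compared with the description of the smoothness of a Hill potential by its spectral gaps \cite{MO,Tr}. For corners and the Dirichlet Laplacian, see \cite{LR}.

Some a priori hypothesis on $\Omega$ is necessary. There are rectifiable Jordan domains other than discs whose Riemann map satisfies $|\varphi'|=1$ almost everywhere on the circle \cite{DSS}. With the variational definition used below, they have the spectrum of the disc. We do not treat multiply connected domains, nor the classes $B^s_{p,p}$ with $p\neq2$.

\subsection{Structure of the paper}
Section \ref{secPrelim} collects the background and rewrites the Steklov problem in terms of $G$. In Section \ref{secRegularity} we characterize the regularity of $\partial\Omega$ through $\kappa$. In Section \ref{secReduction} we deduce the main results from two estimates for $\Theta$, which are then proved in Sections \ref{secLower} and \ref{secUpper}.

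\section{Preliminaries}\label{secPrelim}

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The constants may depend on $\Omega$ and $s$, but never on a frequency or a scale. We put $\T=\R/2\pi\Z$ and identify circle homeomorphisms with their increasing lifts. The mean of $u$ on an interval $J$ is $u_J=\fint_J u$.

Let $(e_l)$ be the standard basis of $\ell^2=\ell^2(\Z\setminus\{0\})$, and set
$$De_l=|l|\,e_l,\qquad Se_l=\operatorname{sign}(l)\,e_l.$$
For real $r>0$, $P_r$ is the orthogonal projection onto the span of the $e_l$ with $|l|\le r$. The operator, Hilbert--Schmidt and trace norms are $\norm{\cdot}$, $\norm{\cdot}_\HS$ and $\norm{\cdot}_1$.

\subsection{Function spaces}
The spaces $H^r(\T^d)$ are defined by Fourier series. We use two standard facts, see \cite[Chapters 4 and 5]{RS}. First, for $r>d/2$ the space $H^r(\T^d)$ is an algebra of continuous functions, and it is stable under composition with functions that are smooth near the range. Second,
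\begin{equation}\label{eqProduct}
H^{r_1}(\T^2)\cdot H^{r_2}(\T^2)\subset H^r(\T^2)
\quad\text{if}\quad r_1+r_2>0,\ \ r\le\min(r_1,r_2),\ \ r<r_1+r_2-1 .
\end{equation}

For a function $g$ on $\T$, consider the divided difference
$$\mathcal Dg(x,y)=\frac{g(x)-g(y)}{e^{ix}-e^{iy}}.$$
If $g=e^{imx}$, then $\pm\mathcal Dg$ is the sum of the $|m|$ characters $e^{i(jx+ly)}$ with $j+l=m-1$, where $j,l\ge0$ if $m>0$ and $j,l<0$ if $m<0$. For $|m|\ge3$ these indices satisfy $|j|+|l|\approx|m|$ and $\sum j^2l^2\approx|m|^5$. Hence, for $g\in H^1(\T)$ and $s\geq 1$,
\begin{equation}\label{eqDivided}
g\in H^s(\T)\iff \mathcal Dg\in H^{s-1/2}(\T^2)\iff\partial_x\partial_y\mathcal Dg\in H^{s-5/2}(\T^2).
\end{equation}
Likewise, $\mathcal Dg$ is real analytic when $g$ is.

\subsection{Chord-arc domains and the boundary correspondence}

\begin{definition}
A bounded Jordan domain $\Omega$ of perimeter $2\pi$ is a \emph{chord-arc domain} if the positively oriented arc-length parametrization $\gamma:\T\to\partial\Omega$ is bi-Lipschitz. It is an \emph{$H^s$-domain} if in addition $\gamma\in H^s(\T)$.
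\end{definition}

Fix such a domain and a Riemann map $\varphi:\D\to\Omega$. Define $\psi$ and $h$ by
$$\varphi(e^{i\theta})=\gamma(\psi(\theta)),\qquad h=\psi^{-1}.$$
The following facts are classical \cite[Chapters 5--7]{Po}. Both $\psi$ and $h$ are absolutely continuous and quasisymmetric, hence H\"older continuous, and $\psi'(\theta)=|\varphi'(e^{i\theta})|$ almost everywhere. Moreover $\Omega$ is a Smirnov domain. That is, up to an imaginary constant, $\log\varphi'$ is the Herglotz integral of $\log\psi'$.

We identify $H^{1/2}(\T)/\C$ with $\ell^2$ through $u\mapsto(|l|^{1/2}\hat u(l))_{l\neq0}$. Since $\psi$ is quasisymmetric, the operator $Vu=u\circ\psi$ is bounded and invertible on this space. It preserves the form $\langle Su,v\rangle=\frac1{2\pi i}\int \bar v\,du$, so that
\begin{equation}\label{eqSymplectic}
V^*SV=S,
\end{equation}
see \cite{NS}. We also need three results on regularity.

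\begin{itemize}
\item[(A)] \cite[Theorem 3.1 and Section 2.3, with $p=q=2$]{APS} Let $s>3/2$. Then $\partial\Omega$ has a bi-Lipschitz parametrization in $H^s(\T)$ if and only if $\gamma\in H^s(\T)$, and if and only if $\varphi$ is bi-Lipschitz and belongs to $H^{s+1/2}(\D)$. The inverse of a bi-Lipschitz circle homeomorphism of class $H^s$ is of class $H^s$.
\item[(B)] \cite{Bi} A chord-arc domain is an $H^{3/2}$-domain if and only if $\log\varphi'$ has finite Dirichlet integral.
\item[(C)] \cite{TT,HuS,Sh} The commutator $SV-VS$ is Hilbert--Schmidt if and only if $\log\psi'\in H^{1/2}(\T)$.
\end{itemize}

\begin{lemma}\label{lemCorrespondence}
Let $\Omega$ be a chord-arc domain of perimeter $2\pi$.

\noindent (i) For $s>3/2$, $\Omega$ is an $H^s$-domain if and only if $h$ is a $C^1$-diffeomorphism of class $H^s$.

\noindent (ii) $\Omega$ is an $H^{3/2}$-domain if and only if $\log\psi'\in H^{1/2}$, and if and only if $\log h'\in H^{1/2}$.

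\noindent (iii) $\partial\Omega$ is real analytic if and only if $h$ is a real analytic diffeomorphism.
\end{lemma}

\begin{proof}
(i) If $\Omega$ is an $H^s$-domain, then by (A) and the trace theorem $\psi'=|\varphi'|$ is a positive function in $H^{s-1}(\T)$. Thus $\psi$ and $h$ are diffeomorphisms of class $H^s$.

Conversely, suppose that $h$ is such a diffeomorphism. Then $\log\psi'\in H^{s-1}$. By the Smirnov property, $\log\varphi'$ is continuous on $\overline\D$ with boundary values in $H^{s-1}$. So $\varphi(e^{i\theta})$ is a bi-Lipschitz parametrization of class $H^s$, and (A) applies.

(ii) The first equivalence follows from (B) and the Smirnov property. The second follows from $\log\psi'=-(\log h')\circ\psi$ and the invertibility of $V$.

(iii) If $\partial\Omega$ is analytic, then $\varphi$ extends conformally across the circle, so $\psi'$ is analytic and positive. If $\log\psi'$ is analytic, its Herglotz integral extends across the circle, and so does $\varphi$, with nonvanishing derivative.
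\end{proof}

\subsection{The Steklov problem in the arc-length variable}
The Steklov eigenvalues of a chord-arc domain are the min-max values of the quotient $\int_\Omega|\nabla U|^2/\int_{\partial\Omega}|U|^2$ on harmonic functions with finite Dirichlet integral. For Lipschitz domains this is the usual definition.

Let $u$ be the boundary function of $U$ in the arc-length variable. By conformal invariance, $\int_\Omega|\nabla U|^2=2\pi\norm{Vu}^2$. If $u$ has mean zero, then $\int_{\partial\Omega}|U|^2=2\pi\langle D^{-1}u,u\rangle$. Put
$$G:=V^*V,\qquad X:=\log G,\qquad K:=G-I .$$
It follows that the numbers $1/\sigma_j$, $j\ge1$, are the eigenvalues of the compact positive operator
\begin{equation}\label{eqM}
M(X):=e^{-X/2}D^{-1}e^{-X/2}.
\end{equation}
In particular, with $b=\norm X$,
\begin{equation}\label{eqRough}
e^{-b}\sigma_j^\circ\le\sigma_j\le e^b\sigma_j^\circ .
\end{equation}
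By \eqref{eqSymplectic} we have $V^{-1}=SV^*S$. Therefore
\begin{equation}\label{eqAnti}
V^{-1}SV=SG,\qquad G^{-1}=SGS,\qquad SXS=-X.
\end{equation}

The function $\kappa$ in \eqref{eqKernel} is symmetric and continuous off the diagonal. Since $h$ and $\psi$ are H\"older continuous, it has at most a logarithmic singularity on the diagonal. Thus $\kappa\in L^2(\T^2)$.

\begin{lemma}\label{lemMatrix}
The entries $K_{jl}=\langle Ke_l,e_j\rangle$ satisfy $|K_{jl}|=2|jl|^{1/2}\,|\hat\kappa(-l,j)|$.
\end{lemma}

\begin{proof}
Let $u,v$ be trigonometric polynomials. Use the identity $\sum_{m\ne0}r^{|m|}e^{im\theta}/|m|=-2\log|1-re^{i\theta}|$ and change variables to obtain
$$\sum_{m}r^{|m|}|m|\,\widehat{Vu}(m)\overline{\widehat{Vv}(m)}
=-\frac1{2\pi^2}\iint_{\T^2}\log\big|1-re^{i(h(x)-h(y))}\big|\,u'(x)\overline{v'(y)}\,dx\,dy .$$
Let $r\to1$, using dominated convergence on both sides, and subtract the same formula for $h(x)=x$. This gives
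$$\langle Ku,v\rangle=-\frac1{2\pi^2}\iint_{\T^2}\kappa(x,y)\,u'(x)\overline{v'(y)}\,dx\,dy .$$
Now take $u=|l|^{-1/2}e^{ilx}$ and $v=|j|^{-1/2}e^{ijy}$.
\end{proof}

\section{Regularity of the boundary correspondence}\label{secRegularity}

In this section we show that $K$ records the regularity of $\partial\Omega$ without loss.

\begin{theorem}\label{theoKernel}
Let $\Omega$ be a chord-arc domain of perimeter $2\pi$, and let $s\ge3/2$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Omega$ is an $H^s$-domain;
\item[(b)] $\kappa\in H^{s-1/2}(\T^2)$;
\item[(c)] $\sum_{j,l\neq0}(|j|+|l|)^{2s-3}|K_{jl}|^2<\infty$.
\end{enumerate}
Moreover, $\partial\Omega$ is real analytic if and only if $|K_{jl}|\lesssim e^{-c(|j|+|l|)}$ for some $c>0$.
\end{theorem}

The endpoint $s=3/2$ requires a separate estimate. As in \cite{APS}, we sum local oscillations in the manner of Dorronsoro \cite{Do}.

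\begin{lemma}\label{lemEndpoint}
If $\log h'\in H^{1/2}(\T)$, then $\kappa\in H^1(\T^2)$.
\end{lemma}

\begin{proof}
Let $u=\log h'$, regarded as a periodic function on $\R$. Since $u\in VMO$, the John--Nirenberg inequality gives $\fint_Je^{4|u-u_J|}\lesssim1$ for all intervals with $|J|\le3\pi$. In particular $h'\in L^2$.

For $0<|x-y|\le\pi$, let $I$ be the interval with endpoints $x$ and $y$. Then
\begin{align*}
\partial_x\kappa&=\frac{h'(x)}2\cot\frac{h(x)-h(y)}2-\frac12\cot\frac{x-y}2\\
&=\frac1{x-y}\Big(\frac{h'(x)}{(h')_I}-1\Big)+O(1+h'(x)).
\end{align*}
For each $r=2^{-\nu}\pi$, $\nu\ge0$, divide $[0,2\pi]$ into intervals $J_0$ of length $r$. Fix one of them, and put $J=3J_0$ and $v=e^{u-u_J}$. If $x\in J_0$ and $r/2<|x-y|\le r$, then $I\subset J$ and $|I|\ge|J|/6$. By Jensen's inequality, $v_I\ge e^{u_I-u_J}\gtrsim1$. Hence
$$\Big|\frac{h'(x)}{(h')_I}-1\Big|=\frac{|v(x)-v_I|}{v_I}\lesssim|v(x)-1|+\fint_J|v-1| .$$
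The integral of the square of the main term of $\partial_x\kappa$ over these pairs $(x,y)$ is therefore at most a constant times
$$\fint_J|v-1|^2\lesssim\Big(\fint_J|u-u_J|^4\Big)^{1/2}\lesssim|J|^{-1/2}\iint_{J\times J}\frac{|u(x)-u(y)|^2}{|x-y|^{3/2}}\,dx\,dy .$$
In the first step we used $|e^z-1|\le|z|e^{|z|}$ and the Cauchy--Schwarz inequality. The second step is the scaled embedding $H^{1/4}\subset L^4$.

The sum of $|J|^{-1/2}$ over those $J$ which contain two given points $x,y$ is $\lesssim|x-y|^{-1/2}$. Summing over all $J$, we obtain a bound by $\norm u_{H^{1/2}}^2$. Thus the pointwise derivative $\partial_x\kappa$ is in $L^2(\T^2)$.

For almost every $y$, the function $\kappa(\cdot,y)$ is locally absolutely continuous off $y$ and tends to $\log h'(y)$ from both sides. So $\partial_x\kappa$ is also the distributional derivative. By symmetry the same holds for $\partial_y\kappa$.
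\end{proof}

\begin{proof}[Proof of Theorem \ref{theoKernel}]
Put $q=\mathcal D(e^{ih})$, so that $\kappa=\log|q|$.

\emph{(a) implies (b).} For $s=3/2$, combine Lemmas \ref{lemCorrespondence}(ii) and \ref{lemEndpoint}. For $s>3/2$, Lemma \ref{lemCorrespondence}(i) and \eqref{eqDivided} give $q\in H^{s-1/2}(\T^2)$. The function $q$ is continuous and has no zeros, because $|q|=h'$ on the diagonal. As $s-1/2>1$, we get $\kappa\in H^{s-1/2}(\T^2)$. In the same way, $\kappa$ is analytic if $\partial\Omega$ is, and then $K_{jl}$ decays exponentially.

\emph{(b) implies (c)} by Lemma \ref{lemMatrix}, since $|jl|\le(|j|+|l|)^2$.

\emph{(c) implies (a).} If $s=3/2$, then $K$ is Hilbert--Schmidt, and by \eqref{eqAnti} so is $SV-VS=VSK$. We conclude by (C) and Lemma \ref{lemCorrespondence}(ii).

Assume now that $\rho:=2s-3>0$. By Lemma \ref{lemMatrix},
\begin{equation}\label{eqMixed}
\sum_{j,l\ne0}|jl|\,(|j|+|l|)^\rho\,|\hat\kappa(j,l)|^2<\infty .
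\end{equation}
We first recover $h$ with an arbitrarily small loss of smoothness, and then remove the loss.

\smallskip
\emph{Step 1: $h$ is a $C^1$-diffeomorphism.} Let
$$\kappa_0(x,y)=\sum_{j,l\neq0}\hat\kappa(j,l)e^{i(jx+ly)}.$$
The series converges absolutely, by \eqref{eqMixed} and the Cauchy--Schwarz inequality. We have $\kappa(x,y)=\kappa_0(x,y)+a(x)+a(y)$ almost everywhere, for some $a\in L^2(\T)$.

For almost every $y$, this identity shows that $a$ agrees almost everywhere with a function continuous off $y$. Using two such points, we see that $a$ may be taken continuous. So $\kappa$ extends continuously to $\T^2$. It follows that $h\in C^1$ and $h'(x)=e^{\kappa(x,x)}>0$.

\smallskip
\emph{Step 2: $h$ is of class $H^{s'}$ for all $s'<s$.} The function $a$ cancels in the expression $\kappa(x,x)-2\kappa(x,y)+\kappa(y,y)$. Exponentiating, we find for $x\ne y$ that
\begin{equation}\label{eqRecover}
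\frac{\partial}{\partial x}\cot\frac{h(x)-h(y)}2
=-\frac{\exp\big(\kappa_0(x,x)-2\kappa_0(x,y)+\kappa_0(y,y)\big)}{2h'(y)\sin^2\frac{x-y}2}.
\end{equation}
By \eqref{eqMixed} and Fubini's theorem, $\kappa_0(\cdot,y)\in H^{s-1}(\T)$ for almost every $y$. The $m$-th Fourier coefficient of $\kappa_0(x,x)$ is the sum of $\hat\kappa(j,l)$ over $j+l=m$ with $j,l\ne0$, and
$$\sum_{j+l=m,\ j,l\neq0}\frac1{|jl|(|j|+|l|)^\rho}\lesssim\frac{\log(2+|m|)}{(1+|m|)^{1+\rho}} .$$
By the Cauchy--Schwarz inequality and \eqref{eqMixed}, $\kappa_0(x,x)\in H^{s'-1}(\T)$ for all $s'<s$.

Take $3/2<s'<s$. For almost every $y$, the right side of \eqref{eqRecover} is locally in $H^{s'-1}$ off $y$, so $h$ is locally in $H^{s'}$ off $y$. Two choices of $y$ prove the claim.

If $K_{jl}$ decays exponentially, then $\kappa_0$ is analytic, and \eqref{eqRecover} shows that $h$ is analytic. By Lemma \ref{lemCorrespondence}(iii), this proves the last assertion of the theorem.

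\smallskip
\emph{Step 3: $h$ is of class $H^s$.} Choose $s'<s$ with $s'>s-1$ and $2s'>s+3/2$. Then $t:=s'-1/2>1$. We can write $q=e^{\tilde\kappa}$, where
$$\tilde\kappa(x,y)=\kappa(x,y)+\tfrac i2\big(h(x)-x\big)+\tfrac i2\big(h(y)-y\big).$$
By Step 2 and the proof that (a) implies (b), both $q$ and $\tilde\kappa$ belong to $H^t(\T^2)$. In the sense of distributions,
\begin{equation}\label{eqLeibniz}
\partial_x\partial_yq=q\,\partial_x\partial_y\kappa+\partial_xq\,\partial_y\tilde\kappa .
\end{equation}
Since $|jl|^2(|j|+|l|)^{2s-5}\le|jl|(|j|+|l|)^\rho$, estimate \eqref{eqMixed} gives $\partial_x\partial_y\kappa\in H^{s-5/2}$. We have $t>1$ and $-1<s-5/2\le t$, so by \eqref{eqProduct} the first term in \eqref{eqLeibniz} lies in $H^{s-5/2}$.

The second term is a product of two elements of $H^{t-1}$, with $t-1>0$. Our choice of $s'$ ensures that $s-5/2\le t-1$ and $s-5/2<2(t-1)-1$. So this term lies in $H^{s-5/2}$ too. By \eqref{eqDivided}, $e^{ih}\in H^s(\T)$, and Lemma \ref{lemCorrespondence}(i) gives (a).
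\end{proof}

\section{Proofs of Theorems \ref{theoMain} and \ref{theoSmooth}}\label{secProof}

It remains to relate $K$ to the spectrum. Only the last identity in \eqref{eqAnti} is needed for this, so we work in the following generality.

\begin{definition}
A bounded self-adjoint operator $X$ on $\ell^2$ is \emph{admissible} if $SXS=-X$. With $M(X)$ as in \eqref{eqM}, we set
$$\Theta_X(\lambda):=\tr\log^+\big(\lambda M(X)\big)-\tr\log^+\big(\lambda D^{-1}\big).$$
\end{definition}

For $X=\log G$ this is the function $\Theta$ in \eqref{eqTheta}. Note that an admissible operator has zero diagonal in the basis $(e_l)$.

\subsection{Reduction to two estimates}\label{secReduction}

The two estimates are the following.

\begin{proposition}\label{propLower}
Let $X$ be admissible with $\norm X\le b$. Then $\Theta_X\ge0$, and for every $N\ge1$,
$$\sum_{N\le|l|\le2N}\norm{Xe_l}^2\le C_b\int_{N/8}^{16N}\Theta_X(\lambda)\frac{d\lambda}\lambda .$$
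\end{proposition}

\begin{proposition}\label{propUpper}
Let $X$ be admissible with $\norm X\le b$. Let $N\ge1$, put $\beta=32e^b$, and set
$$X_0=P_{N/\beta}XP_{N/\beta}+(I-P_{\beta N})X(I-P_{\beta N}).$$
Then
$$\int_N^{2N}\Theta_X(\lambda)\frac{d\lambda}\lambda\le C_b\norm{X-X_0}_\HS^2 .$$
\end{proposition}

Let us express them in terms of $K$ when $X=\log G$. On $[-b,b]$ we have $|e^x-1|\approx|x|$, so $\norm{Ke_l}\approx\norm{Xe_l}$. Proposition \ref{propLower} thus gives
\begin{equation}\label{eqLowerK}
\sum_{N\le|l|\le2N}\ \sum_{j\ne0}|K_{jl}|^2\lesssim\int_{N/8}^{16N}\Theta(\lambda)\frac{d\lambda}\lambda .
\end{equation}
Next, let $P=P_{N/\beta}$. The resolvent formula for the logarithm yields
$$[P,X]=\int_0^\infty(G+\tau)^{-1}[P,K](G+\tau)^{-1}d\tau,$$
and hence $\norm{[P,X]}_\HS\le e^b\norm{[P,K]}_\HS$. Inspecting the entries of $X-X_0$, we also have
$$\norm{X-X_0}_\HS^2\le2\sum_{N/\beta<|l|\le\beta N}\norm{Xe_l}^2+\norm{[P,X]}_\HS^2 .$$
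Let $R_N$ be the set of pairs $(j,l)$ with $\max(|j|,|l|)>N/\beta$ and $\min(|j|,|l|)\le\beta N$. Proposition \ref{propUpper} then gives
\begin{equation}\label{eqUpperK}
\int_N^{2N}\Theta(\lambda)\frac{d\lambda}\lambda\lesssim\sum_{(j,l)\in R_N}|K_{jl}|^2 .
\end{equation}

We also need to pass from $\Theta$ to the sequences in \eqref{eqSequences}.

\begin{lemma}\label{lemSequences}
We have $\delta_n\ge0$ for all $n$. The integral $\int_0^\infty\Theta(\lambda)\lambda^{2s-4}d\lambda$ is comparable to the left side of \eqref{eqCriterion}. Moreover, $\int_0^\infty\Theta(\lambda)e^{c\lambda}d\lambda<\infty$ for some $c>0$ if and only if $\eps_j$ and $\delta_n$ both decay exponentially.
\end{lemma}

\begin{proof}
At $\lambda=\sigma_{2n}$, the inequality $\Theta(\lambda)\ge0$ gives
$$\sum_{j\le2n}\log\frac\lambda{\sigma_j}=\sum_{j\ge1}\log^+\frac\lambda{\sigma_j}\ge\sum_{j\ge1}\log^+\frac\lambda{\sigma_j^\circ}\ge\sum_{j\le2n}\log\frac\lambda{\sigma_j^\circ}.$$
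This is $\delta_n\ge0$.

Put $\delta_0=0$, and let $I_j$ be the interval with endpoints $\sigma_j$ and $\sigma_j^\circ$. For $n<\lambda<n+1$ we have $\sigma_j^\circ<\lambda$ exactly when $j\le2n$. Therefore
\begin{align*}
\Theta(\lambda)&=\delta_n+\sum_{j\le2n}\log^+\frac{\sigma_j}\lambda+\sum_{j>2n}\log^+\frac\lambda{\sigma_j}
=\delta_n+\sum_{j\ge1}\mathbf 1_{I_j}(\lambda)\Big|\log\frac\lambda{\sigma_j}\Big| .
\end{align*}
All terms are nonnegative. By \eqref{eqRough}, $\lambda\approx j$ on $I_j$, so $\int_{I_j}|\log(\lambda/\sigma_j)|\,d\lambda\approx\eps_j^2/j$. Both remaining claims follow by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoMain}]
Put $\rho=2s-3\ge0$. By Lemma \ref{lemSequences}, condition \eqref{eqCriterion} is equivalent to
\begin{equation}\label{eqMoment}
\int_0^\infty\Theta(\lambda)\lambda^{\rho}\,\frac{d\lambda}\lambda<\infty .
\end{equation}
There is no issue near $0$, since $\Theta$ is continuous and vanishes for $\lambda\le e^{-b}$.

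Assume \eqref{eqMoment}. Multiply \eqref{eqLowerK} by $N^\rho$ and sum over $N=1,2,4,\dots$. We get $\sum_{j,l}|l|^\rho|K_{jl}|^2<\infty$. As $K$ is self-adjoint, this is condition (c) of Theorem \ref{theoKernel}. Hence $\Omega$ is an $H^s$-domain.

Conversely, let $\Omega$ be an $H^s$-domain, so that $\kappa\in H^{s-1/2}(\T^2)$. Given $(j,l)$, write $m=\min(|j|,|l|)$ and $m'=\max(|j|,|l|)$. This pair belongs to $R_N$ only if $m/\beta\le N<\beta m'$. The sum of $N^\rho$ over such dyadic $N$ is
$$\lesssim (m')^\rho\big(1+\log(m'/m)\big)\le (m')^{\rho+1}/m .$$
By \eqref{eqUpperK} and Lemma \ref{lemMatrix},
$$\int_1^\infty\Theta(\lambda)\lambda^\rho\frac{d\lambda}\lambda\lesssim\sum_{j,l\ne0}(|j|+|l|)^{\rho+2}|\hat\kappa(j,l)|^2\lesssim\norm\kappa_{H^{s-1/2}}^2<\infty .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoSmooth}]
By Theorem \ref{theoMain}, $\partial\Omega$ is $C^\infty$ if and only if both $\eps_j$ and $\delta_n$ decay faster than any power.

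By \eqref{eqLowerK} and \eqref{eqUpperK}, the entries $K_{jl}$ decay exponentially if and only if $\int\Theta(\lambda)e^{c\lambda}d\lambda<\infty$ for some $c>0$. So Theorem \ref{theoKernel} and Lemma \ref{lemSequences} show that $\partial\Omega$ is analytic if and only if both sequences decay exponentially.

Finally, if $\delta_n\to0$, then $\delta_n=\sum_{j>2n}\log(1+\eps_j/\sigma_j^\circ)$. In that case $\delta_n$ inherits either type of decay from $\eps_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroIso}]
Weyl's law $\sigma_j\sim\pi j/|\partial\Omega|$ holds for planar Lipschitz domains \cite{KLP}. So the two perimeters agree, and after a common dilation both equal $2\pi$. The sequences \eqref{eqSequences} then coincide, and the two theorems apply.

For the last statement, a $C^{1,\alpha}$-domain with $\alpha>1/2$ is an $H^{3/2}$-domain. At a corner $\gamma'$ has a jump, so $\gamma'\notin H^{1/2}$.
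\end{proof}

\subsection{Convexity and the lower bound}\label{secLower}

It suffices to prove both propositions for matrices. Indeed, the operators $X^{(r)}=P_rXP_r$ are admissible, have norm at most $b$, and converge strongly to $X$. Since $D^{-1/2}$ is compact, $M(X^{(r)})\to M(X)$ in norm. The number of eigenvalues above a given positive level is bounded uniformly in $r$, so $\Theta_{X^{(r)}}\to\Theta_X$ locally uniformly.

The left side in Proposition \ref{propLower} passes to the limit by strong convergence. The right side in Proposition \ref{propUpper} does not increase under truncation. Finally, $M(X^{(r)})=D^{-1}$ on the kernel of $P_r$, so this subspace contributes nothing to $\Theta_{X^{(r)}}$. From now on, all operators act on the range of $P_r$ for a fixed large $r$. No constant will depend on $r$.

Given $0\le\omega\in C_c^\infty(0,\infty)$, define
$$F(a)=\int_0^\infty\log^+(\lambda a)\,\omega(\lambda)\frac{d\lambda}\lambda,\qquad
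\eta(a)=aF'(a)=\int_{1/a}^\infty\omega(\lambda)\frac{d\lambda}\lambda .$$
These functions are smooth on $(0,\infty)$, $\eta$ is nondecreasing, and
\begin{equation*}
\Phi(X):=\int_0^\infty\Theta_X(\lambda)\,\omega(\lambda)\frac{d\lambda}\lambda=\tr F(M(X))-\tr F(D^{-1}).
\end{equation*}

We recall the Daleckii--Krein formula \cite[Theorem V.3.3]{Bh}. Let $A_t$ be a smooth path of positive matrices and $\chi$ a smooth function. In an orthonormal eigenbasis of $A_t$, with eigenvalues $a_i$,
\begin{equation}\label{eqDK}
\big(\partial_t\,\chi(A_t)\big)_{ij}=\frac{\chi(a_i)-\chi(a_j)}{a_i-a_j}\,(\dot A_t)_{ij}.
\end{equation}
Here and below, divided differences at equal points are derivatives. We abbreviate
$$\chi\{a,a'\}:=\frac{a+a'}2\cdot\frac{\chi(a)-\chi(a')}{a-a'} .$$
With $x=|\log(a/a')|>0$, we have $\frac{a+a'}{2|a-a'|}=\frac12\coth\frac x2$, and
\begin{equation}\label{eqCoth}
\max\Big(\frac1x,\frac12\Big)\le\frac12\coth\frac x2\le\frac1x+\frac12 .
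\end{equation}
In particular,
\begin{equation}\label{eqBounded}
|\chi\{a,a'\}|\le\sup_{\tau>0}|\tau\chi'(\tau)|+\sup_{\tau>0}|\chi(\tau)| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{propLower}]
Let $M_t=M(tX)$ and $\phi(t)=\Phi(tX)$. Since $\dot M_t=-\frac12(XM_t+M_tX)$,
$$\phi'(t)=\tr\big(F'(M_t)\dot M_t\big)=-\tr\big(\eta(M_t)X\big).$$
The matrix $M_0$ is diagonal and $X$ has zero diagonal, so $\phi(0)=\phi'(0)=0$.

Write $X_{ij}$ for the entries of $X$ in an orthonormal eigenbasis of $M_t$, with eigenvalues $a_i$. By \eqref{eqDK}, for every smooth $\chi$,
\begin{equation}\label{eqFlow}
\big(\partial_t\,\chi(M_t)\big)_{ij}=-\chi\{a_i,a_j\}X_{ij}.
\end{equation}
Taking $\chi=\eta$, we obtain
\begin{equation}\label{eqConvex}
\phi''(t)=\sum_{i,j}\eta\{a_i,a_j\}\,|X_{ij}|^2\ge0,\qquad
\Phi(X)=\int_0^1(1-t)\phi''(t)\,dt .
\end{equation}
Thus $\Phi(X)\ge0$ for every $\omega\ge0$, which proves that $\Theta_X\ge0$.

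Now fix smooth functions $\omega_1,\chi_1$ with values in $[0,1]$ such that
$$\omega_1=1\text{ on }[\tfrac14,8],\quad \operatorname{supp}\omega_1\subset[\tfrac18,16],\qquad
\chi_1=1\text{ on }[\tfrac12,1],\quad \operatorname{supp}\chi_1\subset[\tfrac14,2].$$
Take $\omega(\lambda)=\omega_1(\lambda/N)$ and $\chi(a)=\chi_1(Na)$.

If $a\in\operatorname{supp}\chi$, then $\omega=1$ on $[\frac1{2a},\frac2a]$. Hence $|\eta(a)-\eta(a')|\ge\min(|\log(a/a')|,\log2)$ for all $a'>0$. By \eqref{eqCoth},
$$\eta\{a,a'\}\ge\tfrac12\log2\qquad\text{whenever $a$ or $a'$ lies in }\operatorname{supp}\chi .$$
The quantity $\chi\{a,a'\}$ vanishes for all other pairs, and by \eqref{eqBounded} it is bounded independently of $N$. So \eqref{eqFlow} and \eqref{eqConvex} give, with an absolute constant $C$,
$$\norm{X\chi(M_t)}_\HS^2+\norm{\partial_t\,\chi(M_t)}_\HS^2\le C\phi''(t).$$
This lets us return to $t=0$. For $0\le t\le1/2$,
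\begin{align*}
\norm{X\chi(M_0)}_\HS&\le\norm{X\chi(M_t)}_\HS+b\int_0^t\norm{\partial_\tau\chi(M_\tau)}_\HS d\tau\\
&\le C\phi''(t)^{1/2}+Cb\Big(\int_0^{1/2}\phi''(\tau)\,d\tau\Big)^{1/2}.
\end{align*}
Squaring and integrating over $t\in[0,1/2]$, we get
$$\norm{X\chi(M_0)}_\HS^2\le C(1+b^2)\int_0^{1/2}\phi''(t)\,dt\le2C(1+b^2)\,\Phi(X).$$
Finally, $\chi(M_0)e_l=e_l$ for $N\le|l|\le2N$, and $\Phi(X)\le\int_{N/8}^{16N}\Theta_X(\lambda)\,d\lambda/\lambda$.
\end{proof}

\subsection{The upper bound}\label{secUpper}

\begin{proof}[Proof of Proposition \ref{propUpper}]
We keep $\omega(\lambda)=\omega_1(\lambda/N)$. Since $\Theta_X\ge0$ and $\omega=1$ on $[N,2N]$, it suffices to estimate $\Phi(X)$. The operator $X_0$ is admissible and $\norm{X_0}\le b$.

We claim that $\Phi(X_0)=0$. The matrices $M(X_0)$ and $D^{-1}$ are both block diagonal with respect to the ranges
$$|l|\le N/\beta,\qquad N/\beta<|l|\le\beta N,\qquad |l|>\beta N.$$
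Let $N/8\le\lambda\le16N$. On the middle block the two matrices agree. On the last block their eigenvalues are at most $e^b/(\beta N)<1/\lambda$, so they contribute nothing to $\Theta_{X_0}(\lambda)$. On the first block their eigenvalues are at least $e^{-b}\beta/N>1/\lambda$. The contribution of this block is therefore the logarithm of the ratio of the two determinants, which equals $-\tr(P_{N/\beta}XP_{N/\beta})=0$. This proves the claim.

Put $W=X-X_0$, $X_t=X_0+tW$ and $\phi(t)=\Phi(X_t)$. The matrix $X_t$ is admissible for every real $t$, so $\phi\ge0$ on $\R$ by Proposition \ref{propLower}. Since $\phi(0)=0$, we also have $\phi'(0)=0$. It remains to show that
\begin{equation}\label{eqSecond}
|\phi''(t)|\le C_b\norm W_\HS^2\qquad\text{for }0\le t\le1 .
\end{equation}

For these $t$ we have $\norm{X_t}\le b$. Let $E_t=e^{-X_t}$. Differentiating the exponential series term by term gives
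$$\|\dot E_t\|_\HS\le e^b\norm W_\HS,\qquad \|\ddot E_t\|_1\le e^b\norm W_\HS^2 .$$
The matrix $A_t=D^{-1/2}E_tD^{-1/2}$ has the same eigenvalues as $M(X_t)$. Fix $t$, drop it from the notation, and take the polar decomposition $E^{1/2}D^{-1/2}=UA^{1/2}$. Then
$$\dot A=A^{1/2}YA^{1/2},\qquad\ddot A=A^{1/2}ZA^{1/2},$$
where $Y=U^*E^{-1/2}\dot EE^{-1/2}U$ and $Z=U^*E^{-1/2}\ddot EE^{-1/2}U$. In particular,
$$\norm Y_\HS\le e^{2b}\norm W_\HS,\qquad\norm Z_1\le e^{2b}\norm W_\HS^2 .$$
Differentiate $\phi'=\tr(F'(A)\dot A)$ with the help of \eqref{eqDK}. In an orthonormal eigenbasis of $A$,
\begin{align*}
\phi''&=\tr\big(F'(A)\ddot A\big)+\sum_{i,j}\frac{F'(a_i)-F'(a_j)}{a_i-a_j}\,a_ia_j|Y_{ij}|^2\\
&=\tr\big(\eta(A)Z\big)+\sum_{i,j}\Big(\eta\{a_i,a_j\}-\frac{\eta(a_i)+\eta(a_j)}2\Big)|Y_{ij}|^2 .
\end{align*}
We have $0\le\eta\le\log128$ and $0\le a\eta'(a)=\omega(1/a)\le1$. By \eqref{eqBounded}, the coefficients in the last sum are bounded by an absolute constant. Hence $|\phi''|\le C(\norm Z_1+\norm Y_\HS^2)$, which is \eqref{eqSecond}. Taylor's formula now gives $\Phi(X)=\phi(1)\le C_b\norm W_\HS^2$.
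\end{proof}

\begin{thebibliography}{DGMRV}

\bibitem[APS]{APS} K. Astala, M. Prats and E. Saksman, Global smoothness of quasiconformal mappings in the Triebel--Lizorkin scale. arXiv:1901.07844.

\bibitem[Bh]{Bh} R. Bhatia, \emph{Matrix Analysis}. Springer, 1997.

\bibitem[BJ]{BJ} R. Bhatia and T. Jain, On symplectic eigenvalues of positive definite matrices. \emph{J. Math. Phys.} 56 (2015).

\bibitem[Bi]{Bi} C. J. Bishop, Weil--Petersson curves, $\beta$-numbers, and minimal surfaces. \emph{Ann. of Math.} (2025).

\bibitem[CGGS]{CGGS} B. Colbois, A. Girouard, C. Gordon and D. Sher, Some recent developments on the Steklov eigenvalue problem. \emph{Rev. Mat. Complut.} 37 (2024).

\bibitem[Do]{Do} J. R. Dorronsoro, Mean oscillation and Besov spaces. \emph{Canad. Math. Bull.} 28 (1985).

\bibitem[DGMRV]{DGMRV} E. B. Dryden, C. Gordon, J. Moreno, J. Rowlett and C. Villegas-Blas, The Steklov spectrum of convex polygonal domains II: investigating spectral determination. Preprint.

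\bibitem[DSS]{DSS} P. L. Duren, H. S. Shapiro and A. L. Shields, Singular measures and domains not of Smirnov type. \emph{Duke Math. J.} 33 (1966).

\bibitem[Ed]{Ed} J. Edward, An inverse spectral result for the Neumann operator on planar domains. \emph{J. Funct. Anal.} 111 (1993).

\bibitem[EW]{EW} J. Edward and S. Wu, Determinant of the Neumann operator on smooth Jordan curves. \emph{Proc. Amer. Math. Soc.} 111 (1991).

\bibitem[GP]{GP} A. Girouard and I. Polterovich, Spectral geometry of the Steklov problem. \emph{J. Spectr. Theory} 7 (2017).

\bibitem[HPS]{HPS} J. Hersch, L. E. Payne and M. M. Schiffer, Some inequalities for Stekloff eigenvalues. \emph{Arch. Rational Mech. Anal.} 57 (1975).

\bibitem[HS]{HuS} Y. Hu and Y. Shen, On quasisymmetric homeomorphisms. \emph{Israel J. Math.} 191 (2012).

\bibitem[JS1]{JS1} A. Jollivet and V. Sharafutdinov, Steklov zeta-invariants and a compactness theorem for isospectral families of planar domains. \emph{J. Funct. Anal.} 275 (2018).

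\bibitem[JS2]{JS2} A. Jollivet and V. Sharafutdinov, An estimate for the Steklov zeta function of a planar domain derived from a first variation formula. \emph{J. Geom. Anal.} 32 (2022).

\bibitem[KLP]{KLP} M. Karpukhin, J. Lagac\'e and I. Polterovich, Weyl's law for the Steklov problem on surfaces with rough boundary. \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem[KLPPS]{KLPPS} S. Krymski, M. Levitin, L. Parnovski, I. Polterovich and D. A. Sher, Inverse Steklov spectral problem for curvilinear polygons. \emph{Int. Math. Res. Not.} (2021).

\bibitem[LPPS]{LPPS} M. Levitin, L. Parnovski, I. Polterovich and D. A. Sher, Sloshing, Steklov and corners: asymptotics of Steklov eigenvalues for curvilinear polygons. \emph{Proc. Lond. Math. Soc.} 125 (2022).

\bibitem[LR]{LR} Z. Lu and J. Rowlett, One can hear the corners of a drum. \emph{Bull. Lond. Math. Soc.} 48 (2016).

\bibitem[MO]{MO} V. A. Marchenko and I. V. Ostrovskii, A characterization of the spectrum of Hill's operator. \emph{Mat. Sb.} 97 (1975).

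\bibitem[NS]{NS} S. Nag and D. Sullivan, Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle. \emph{Osaka J. Math.} 32 (1995).

\bibitem[PST]{PST} I. Polterovich, D. A. Sher and J. A. Toth, Nodal length of Steklov eigenfunctions on real-analytic Riemannian surfaces. \emph{J. Reine Angew. Math.} 754 (2019).

\bibitem[Po]{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem[Ro]{Ro} G. V. Rozenblum, On the asymptotics of the eigenvalues of certain two-dimensional spectral problems. \emph{Selecta Math. Soviet.} 5 (1986).

\bibitem[RS]{RS} T. Runst and W. Sickel, \emph{Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations}. De Gruyter, 1996.

\bibitem[Sh]{Sh} Y. Shen, Weil--Petersson Teichm\"uller space. \emph{Amer. J. Math.} 140 (2018).

\bibitem[TT]{TT} L. A. Takhtajan and L.-P. Teo, Weil--Petersson metric on the universal Teichm\"uller space. \emph{Mem. Amer. Math. Soc.} 183 (2006).

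\bibitem[Tr]{Tr} E. Trubowitz, The inverse problem for periodic potentials. \emph{Comm. Pure Appl. Math.} 30 (1977).

\end{thebibliography}

\end{document}
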